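\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\title{Balanced Allocation on Arbitrary Dynamic Hypergraphs:\\ Online Is Almost as Good as Offline}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
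\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spl}{split}
\DeclareMathOperator{\cross}{cross}
\DeclareMathOperator{\move}{move}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\dv}{div}

\begin{document}
\maketitle

\begin{abstract}
We allocate $m$ balls to $n$ bins, where ball $t$ must go to a bin of a random set $D_t$. The sets are independent and their distributions are known, but otherwise arbitrary. We prove that seeing all the sets in advance improves the \emph{gap} between the largest and smallest load by at most a polylogarithmic factor. If an offline allocation has expected gap at most $H\ge1$ at each time, then an online strategy has gap $\Oh(H\log^3(nm))$ at all times, with high probability. For regular dynamic hypergraphs, and for all identically distributed sets, the bound at each time improves to $\Oh(H\log^3(nH))$, however many balls are thrown.

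For regular dynamic hypergraphs with a bounded number of choices, we also determine the optimal gap up to a polylogarithmic factor. It is given by an isoperimetric inequality for cuts that move over time. Knowledge of the future hypergraphs is necessary: without it the gap can be $\Omega(\sqrt n)$ where otherwise it is $\Oh(\log^3 n)$. Such knowledge is not needed if every hypergraph is well connected, and we obtain gap $\Oh(\log^2n)$ on any sequence of connected regular graphs of bounded degree.

The main tool is a causal version of R\"acke's oblivious routing theorem, in which no demand may use an edge from its own past.
\end{abstract}

\section{Introduction}

Azar et al.~\cite{ABKU} showed that if each of $n$ balls goes to the lighter of two random bins out of $n$, then the maximum load is $\log_2\log n+\Oh(1)$ with high probability. Berenbrink et al.~\cite{BCSV} proved that this bound on the excess over the average persists for any number of balls. Both results let a ball choose among all the bins. In a network, however, a request can usually reach only a few servers, and those servers change over time.

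Kenthapadi and Panigrahy~\cite{KP} modelled such restrictions by letting each ball choose between the ends of a random edge of a regular graph. Godfrey~\cite{God} gave each ball its own hypergraph, with edges of at least logarithmic size. Greenhill, Mans and Pourmiri~\cite{GMP} studied $d$ random choices from a random edge of a changing hypergraph. They asked under which conditions the power of choice survives, and showed that balancedness, low pair visibility and a size condition suffice for maximum load $\log_d\log n+\Oh(1)$. These upper bounds concern $\Oh(n)$ balls.

When there are many more balls than bins, the usual objective is the gap between the largest and smallest load, and the work closest to ours assumes a fixed graph. Peres, Talwar and Wieder~\cite{PTW} bounded the gap of the greedy rule in terms of edge expansion. Bansal and Feldheim~\cite{BF} used R\"acke decompositions to design a non-greedy strategy with gap $\Oh((\Delta/k)\log^4n\log\log n)$ on every $\Delta$-regular $k$-edge-connected graph. Okechukwu~\cite{Oke2} improved this to $\Oh((\Delta/k)\log^3n\log\log n)$, and to $\Oh(\log^2 n)$ on the cycle. The same paper gives a lower bound in terms of fixed cuts, and shows that it need not control the gap when bins have unequal capacities. Leaving the greedy rule is unavoidable, since its gap on the cycle is $\Omega(\sqrt n)$~\cite{Oke1}.

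For a fixed but arbitrary graph, Bansal et al.~\cite{BPSS} gave an online algorithm whose maximum load is within a factor $\Oh(\log\log n)$ of the offline optimum. A multiplicative guarantee for the maximum load does not bound the gap, because the average load grows with the number of balls.

We answer the question of~\cite{GMP} for the gap, up to polylogarithmic factors, for every dynamic hypergraph and when any strategy may be used. A small gap is achievable online exactly when it is achievable in hindsight.

\subsection{Our Results}

Let $[n]$ be the set of bins, where $n\ge2$. A \emph{dynamic hypergraph} is a finite or infinite sequence $\mu_1,\mu_2,\dots$ of probability distributions on nonempty subsets of $[n]$. Ball $t$ is offered a set $D_t$ with law $\mu_t$, and the sets are independent. This includes each of the models above.

An \emph{allocation} is a sequence of random bins $y_t\in D_t$. It may depend on all the sets, including future ones, and on further randomness. An \emph{online strategy} knows the distributions, but must place ball $t$ after seeing only $D_1,\dots,D_t$. Balls are never moved. We write $Y_t$ for the load vector of a general allocation after $t$ balls, and $X_t$ for that of an online strategy. Let $\Gap(x)=\max_vx(v)-\min_vx(v)$, and note that $|Y_t(v)-t/n|\le\Gap(Y_t)$.

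Throughout, $\gamma\ge1$ is an arbitrary constant, on which implied constants may depend. Logarithms are natural unless a base is shown.

\subsubsection*{Balanced Allocation on Arbitrary Hypergraphs}

Our main theorem allows each bin its own target and tolerance.

\begin{theorem}\label{thm:main}
Let $\mu_1,\dots,\mu_m$ be any dynamic hypergraph, let $L_t(v)$ be real numbers, and let $H_v\ge1$. Suppose that some allocation satisfies $\E|Y_t(v)-L_t(v)|\le H_v$ for all $t\le m$ and $v\in[n]$. Then there is an online strategy such that, with probability at least $1-(nm)^{-\gamma}$,
\[
|X_t(v)-L_t(v)|=\Oh\big(H_v\log^3(nm)\big)\qquad\text{for all $t\le m$ and $v\in[n]$.}
\]
In particular, some online strategy satisfies
\[
\E\max_{t\le m}\Gap(X_t)\le\Oh\big(\log^3(nm)\big)\cdot\Big(1+\inf_{Y}\max_{t\le m}\E\Gap(Y_t)\Big),
\]
where the infimum is over all allocations.
\end{theorem}

We can remove the dependence on $m$ for a large class of inputs.

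\begin{definition}
\underline{\sf Regularity:}\ A dynamic hypergraph is \emph{regular} if, for every $t$, a uniformly random element of $D_t$ is uniform on $[n]$. It is \emph{fractionally regular} if, for every $t$, some randomized rule for picking an element of $D_t$ gives a uniform element of $[n]$.
\end{definition}

Taking $d$ random bins from a random edge of a regular uniform hypergraph, as in~\cite{GMP}, gives a regular dynamic hypergraph. For an infinite sequence, we say that a strategy \emph{maintains gap $G$} if $\E\Gap(X_t)\le G$ and $\Pr[\Gap(X_t)>G]\le n^{-\gamma}$ for every $t$.

\begin{theorem}\label{thm:forever}
Let $\mu_1,\mu_2,\dots$ be fractionally regular, or let all the $\mu_t$ be equal. Suppose that $H\ge1$ and some allocation satisfies $\E|Y_t(v)-t/n|\le H$ for all $t$ and $v$. Then an online strategy maintains gap $\Oh(H\log^3(nH))$.
\end{theorem}

For regular dynamic hypergraphs, the optimal gap has a combinatorial description.

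\begin{definition}\label{def:iso}
\underline{\sf Isoperimetry:}\ A \emph{moving cut} is a sequence $A=(A_t)_{t\ge0}$ of subsets of $[n]$ such that $A_0=\emptyset$ and only finitely many $A_t$ are nonempty. Say that $S$ \emph{splits} $D$ if $D$ meets both $S$ and its complement. For a regular dynamic hypergraph, let
\[
\vol(A)=\sum_t\frac{|A_t|}{n}\Big(1-\frac{|A_t|}{n}\Big),\quad
\spl(A)=\sum_t\Pr[A_t\text{ splits }D_t],\quad
\move(A)=\sum_{t}|A_t\triangle A_{t+1}|.
\]
The \emph{isoperimetric number} $h^*$ is the least $h\ge1$ such that every moving cut satisfies
\[
\sqrt{\vol(A)}\le\spl(A)+h\cdot\move(A).
\]
If there is no such $h$, then $h^*=\infty$.
\end{definition}

The left side is the natural fluctuation in the number of balls that land inside the cut. That fluctuation can be corrected by balls that straddle the cut, or carried away by bins that change sides.

\begin{theorem}\label{thm:iso}
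Let $\mu_1,\mu_2,\dots$ be regular, with $|D_t|\le d$ for all $t$. Every allocation satisfies $\sup_t\E\Gap(Y_t)\ge h^*/17-1$. Conversely, if $h^*<\infty$, then an online strategy maintains gap $\Oh(d\,h^*\log^3(nh^*))$.
\end{theorem}

\underline{Proof Technique:}\ We first keep only the law of the offline choice $y_t$ given $D_t$, a device familiar from online stochastic matching~\cite{MOS}. Placing balls independently according to these laws gives the right expected loads, but random errors build up. A moment calculation shows that the offline allocation forces an isoperimetric inequality like the one above.

We then regard each error as a demand in a network with a node for every bin and time. Flow within one time step is realised by biasing the choice of that ball, as in~\cite{BF}, and flow from one step to the next is an imbalance that a bin holds. The isoperimetric inequality says that the errors are small compared with each cut of this network, so an oblivious routing~\cite{Racke} would dispose of them.

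The difficulty is that such a routing sends flow into the past, asking us to correct errors before they occur. Our main tool, Theorem~\ref{thm:causal}, shows that logarithmic congestion is still possible when every demand must stay in its own future. The proof combines R\"acke's duality argument~\cite{Racke} with the random partitions of~\cite{CKR,FRT}. Deleting the past only increases distances, which lets us amortize the changes in the partitions. Related amortizations appear in decremental graph clustering~\cite{FG,FGH}.

\subsubsection*{Balanced Allocation without Lookahead}

A strategy has \emph{no lookahead} if it learns $\mu_t$ only when ball $t$ arrives. Such strategies cannot satisfy the theorems above.

\begin{theorem}\label{thm:lower}
For every large even $n$ there is a random sequence of perfect matchings of $[n]$, each offered to $n$ consecutive balls, with the following properties. Every realisation has $h^*\le2$, and hence admits an online strategy with gap $\Oh(\log^3n)$. Every strategy with no lookahead has $\E\Gap(X_t)=\Omega(\sqrt n)$ whenever $t\ge n^3$ is a multiple of $n$.
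\end{theorem}

Averaged over the matchings, the sets $D_t$ have a known joint law but are dependent. So independence cannot be dropped from Theorem~\ref{thm:main} either. On the other hand, lookahead is unnecessary if each hypergraph is connected.

\begin{theorem}\label{thm:connected}
Let $\mu_1,\mu_2,\dots$ be regular, with $|D_t|\le d$. Suppose that $\kappa>0$ and that $\Pr[S\text{ splits }D_t]\ge\kappa/n$ for every $t$ and every nonempty proper $S\subset[n]$. Then a strategy with no lookahead, which knows $d$ and $\kappa$, maintains gap $\Oh\big((d/\kappa)\log n\log(nd/\kappa)\big)$.
\end{theorem}

For any sequence of $\Delta$-regular $k$-edge-connected simple graphs we may take $\kappa=2k/\Delta$, which gives gap $\Oh((\Delta/k)\log^2n)$. This improves on the general bounds of~\cite{BF,Oke2} even when the graph never changes.

\begin{remark}
We do not claim that the exponent $3$ is optimal. At least one logarithm is needed in Theorem~\ref{thm:iso}: the complete graph has $h^*=1$ by Proposition~\ref{pro:window}, while some bin is typically not offered to any of the first $\Omega(n\log n)$ balls. Our strategies are not greedy, and for $m=\Oh(n)$ the bounds of~\cite{GMP} on the maximum load are sharper when they apply. We make no claim about running time in general.
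\end{remark}

\subsection{Dynamic Graphs and Hypergraphs with Small Gap}

The following examples illustrate the results. Deferred proofs are in Section~\ref{sec:deferred}.

\begin{itemize}
\item \underline{\sf Changing Cycles.} If each ball is offered a random edge of its own Hamilton cycle, then Theorem~\ref{thm:connected} gives gap $\Oh(\log^2n)$. For prime $n$ this covers the dynamic cycle of~\cite{GMP}, repeated periodically. No visibility assumption is needed.

\item \underline{\sf Connected Windows.} With lookahead, the individual hypergraphs may be disconnected.

\begin{proposition}\label{pro:window}
Divide the balls of a regular dynamic hypergraph into consecutive windows of $Wn$ balls, where $W$ is a positive integer. Suppose that in each window every nonempty proper $S\subset[n]$ splits at least one offered set in expectation. Then $h^*\le W$.
\end{proposition}

\item \underline{\sf Queues.} Consider $n$ servers and a prescribed sequence of $m$ events of two kinds. In an \emph{arrival}, a job must join the queue of a server from a random set. These sets are independent and have known laws. In a \emph{slot}, a specified server completes one waiting job, if it has one.

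\begin{corollary}\label{cor:queue}
Suppose that the longest queue ever seen under some offline assignment has expected length $Q$. Then an online assignment keeps all queues at length $\Oh((Q+1)\log^3(nm))$ throughout, with probability at least $1-(nm)^{-\gamma}$.
\end{corollary}

No spare capacity is assumed. For adversarial arrivals, by contrast, the closely related maximum flow time has deterministic competitive ratio $\Omega(n)$~\cite{ABFGK}.
\end{itemize}

\section{Balanced Allocation on Arbitrary Hypergraphs}\label{sec:main}

In this section we prove Theorems~\ref{thm:main}, \ref{thm:forever} and~\ref{thm:iso}, assuming a key lemma that is proved in Section~\ref{sec:plan}.

\begin{definition}[Baseline]
A \emph{baseline} $q$ specifies a distribution $q_t(\cdot\mid D)$ on $D$ for every $t$ and every nonempty $D\subseteq[n]$. Given $D_t$, draw $a_t$ and $a_t'$ independently from $q_t(\cdot\mid D_t)$, using fresh randomness. Put
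\[
p_t(v)=\Pr[a_t=v],\qquad P_t=p_1+\dots+p_t,\qquad w_t(u,v)=\Pr[a_t=u,\ a'_t=v].
\]
For a moving cut $A$ and prices $h=(h_v)_{v\in[n]}$ with $h_v\ge1$, put
\begin{gather*}
\vol(A)=\sum_tp_t(A_t)\big(1-p_t(A_t)\big),\qquad
\cross(A)=\sum_t\Pr[a_t\in A_t,\ a'_t\notin A_t],\\
\move_h(A)=\sum_{t\ge0}\ \sum_{v\in A_t\triangle A_{t+1}}h_v .
\end{gather*}
If there are only $m$ balls, we require $A_t=\emptyset$ for $t>m$.
\end{definition}

Note that $w_t$ is symmetric. The \emph{uniform baseline} takes $q_t(\cdot\mid D)$ to be uniform on $D$. For a regular dynamic hypergraph it gives the volume of Definition~\ref{def:iso}.

\begin{definition}[Network and plan]
Fix a baseline, a block of $m$ consecutive balls numbered $1,\dots,m$, and numbers $b_v>0$. The undirected network $\N$ has nodes $(v,t)\in[n]\times[m]$ and a sink $\bot$, which we identify with $(v,m+1)$ for every $v$. The nodes $(v,t)$ form \emph{layer} $t$. There are two kinds of edges $e$, with capacities $c_e$:
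\begin{itemize}
\item a \emph{layer edge} $(u,t)(v,t)$ of capacity $w_t(u,v)$, whenever $u\ne v$ and $w_t(u,v)>0$;
\item a \emph{storage edge} $(v,t)(v,t+1)$ of capacity $b_v$, for all $v\in[n]$ and $t\in[m]$.
\end{itemize}
Let $\N_t$ be the subgraph induced by $\bot$ and the layers $t,\dots,m$. A \emph{plan} assigns to each node $x=(v,t)$ a unit flow $f_x$ from $x$ to $\bot$ that is supported on $\N_t$, with $f_\bot=0$. Flows may use edges in either direction and need not respect capacities.
\end{definition}

Orient the storage edges forwards in time and the layer edges arbitrarily. For an edge $e$, define $\varphi_e(x)=f_x(e)$. For a function $\varphi$ on the nodes, write $\varphi_t=\varphi(\cdot,t)\in\R^n$ and
\[
\sigma(\varphi)=\Big(\sum_{t=1}^m\Var_{p_t}(\varphi_{t+1})\Big)^{1/2},
\]
where $\Var_p(g)$ is the variance of $g(v)$ when $v$ has law $p$. The shift in the index reflects that an error made by ball $t$ can first be corrected by ball $t+1$. A plan is \emph{$\eps$-quiet} if
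\[
\sigma(\varphi_e)^2\le\eps c_e^2\quad\text{and}\quad\max_x|\varphi_e(x)|\le\eps c_e\qquad\text{for every edge }e.
\]

\begin{lemma}[Key Lemma]\label{lem:key}
Suppose that a baseline and prices $h_v\ge1$ satisfy
\begin{equation}\label{eq:cut}
\vol(A)\le\move_h(A)\big(\cross(A)+\move_h(A)\big)\qquad\text{for every moving cut }A.
\end{equation}
Let $0<\eps\le1$ and $\alpha=52(1+\log(nm))$. Then for every block of $m$ consecutive balls, the network with $b_v=8\alpha^2h_v/\eps$ has an $\eps$-quiet plan.
\end{lemma}

We next show how an offline allocation yields~\eqref{eq:cut}, and then how a quiet plan yields an online strategy.

\paragraph*{From an Allocation to a Cut Inequality.}
Let $S$ be a sum of independent real random variables, each of mean zero and absolute value at most $1$. If $S$ has variance $V\ge1$, then $\E S^4\le3V^2+V\le4V^2$. H\"older's inequality gives $V^3\le(\E|S|)^2\E S^4$, and so
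\begin{equation}\label{eq:moment}
\E|S|\ge\sqrt V/2 .
\end{equation}

\begin{lemma}\label{lem:offline}
Suppose that a baseline, prices $h_v\ge1$ and an allocation satisfy $\E|Y_t(v)-P_t(v)|\le h_v$ for all $t$ and $v$. Let
$\chi(A)=\sum_t\Pr[\text{exactly one of }a_t,y_t\text{ lies in }A_t]$.
Then every moving cut satisfies
\begin{equation}\label{eq:weak}
\sqrt{\vol(A)}\le2\big(\chi(A)+\move_h(A)\big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\vol(A)\ge1$, since $\move_h(A)\ge1$ unless all the $A_t$ are empty. Summation by parts gives
\[
\sum_t\big(\one[y_t\in A_t]-p_t(A_t)\big)=\sum_t\big\langle Y_t-P_t,\ \one_{A_t}-\one_{A_{t+1}}\big\rangle,
\]
so this sum has expected absolute value at most $\move_h(A)$. Replacing each $y_t$ by $a_t$ changes it by at most $\chi(A)$ in expected absolute value. The $a_t$ are independent, and the new sum has mean zero and variance $\vol(A)$. Now apply~\eqref{eq:moment}.
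\end{proof}

The next lemma strengthens~\eqref{eq:weak}. It is what lets us pay for all later losses with a larger gap, which matters because we cannot give the balls more choices.

\begin{lemma}\label{lem:chop}
Let $\chi(A)=\sum_t\chi_t(A_t)$, where $\chi_t\ge0$ and $\chi_t(\emptyset)=0$. If~\eqref{eq:weak} holds for every moving cut, then every moving cut satisfies
\[
\vol(A)\le17\move_h(A)\big(\chi(A)+\move_h(A)\big).
\]
\end{lemma}

\begin{proof}
Let $M=\move_h(A)$, and assume as before that $M\ge1$. Divide time into intervals, closing an interval as soon as its contribution to $\vol(A)$ reaches $16M^2$. One final interval may remain open. Each step contributes at most $1/4$, so each interval contributes at most $17M^2$.

For a closed interval $I$, let $A^I$ agree with $A$ on $I$ and be empty elsewhere. The triangle inequality gives $\move_h(A^I)\le M$. Hence~\eqref{eq:weak} gives $4M\le2(\chi(A^I)+M)$, that is, $\chi(A^I)\ge M$. So there are at most $\chi(A)/M+1$ intervals.
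\end{proof}

\paragraph*{From a Plan to a Strategy.}
The vector $z$ in the next lemma is an old imbalance to be removed. It is needed only for infinite sequences.

\begin{lemma}\label{lem:run}
Suppose that a block of $m$ balls has an $\eps$-quiet plan, where $1/\eps\ge20(\gamma+3)\log(nm)$. Let $z\in\R^n$ have sum zero. If $z\ne0$, assume that $m\ge16n^2\|z\|_\infty^2$ and that $p_t(v)\ge1/(2n)$ for all $t$ and $v$. Then there is an online strategy such that, with probability at least $1-(nm)^{-\gamma}$,
\[
\big|X_t(v)-P_t(v)+(t/m)z(v)\big|\le b_v+2\qquad\text{for all $t\le m$ and $v\in[n]$.}
\]
Here $X_t$ and $P_t$ count only the balls of the block.
\end{lemma}

\begin{proof}
Let $i_t$ be the bin that the strategy chooses for ball $t$, and let $\pi_t$ be its law conditional on the history before $D_t$ is drawn. Put $\xi_t=\one_{\{i_t\}}-\pi_t$ and $\eta_t=\xi_t+z/m$. Define the flow
\[
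F=\sum_{t=1}^m\sum_{v\in[n]}\eta_t(v)\,f_{(v,t+1)} .
\]
By the definition of a plan, the values of $F$ on the edges of layer $t$ depend only on $\eta_1,\dots,\eta_{t-1}$. They are therefore known when ball $t$ arrives. Let $F_t(u,v)=-F_t(v,u)$ be the flow from $(u,t)$ to $(v,t)$, truncated to the interval $[-w_t(u,v),w_t(u,v)]$.

The strategy draws $a_t$ and $a'_t$. If $F_t(a_t,a'_t)>0$, it chooses $a'_t$ with probability $F_t(a_t,a_t')/w_t(a_t,a'_t)$. In all other cases it chooses $a_t$. This defines the strategy recursively, and
\[
\pi_t=p_t-\dv F_t,\qquad\text{where }\dv F_t(u)=\sum_vF_t(u,v).
\]
Also $\pi_t\le2p_t$, because $i_t\in\{a_t,a'_t\}$.

Fix an edge $e$ and write $\varphi=\varphi_e$. Then
\[
F(e)=\sum_t\langle\varphi_{t+1},\xi_t\rangle+\frac1m\sum_t\langle\varphi_{t+1},z\rangle .
\]
The first sum is a martingale with increments bounded by $R=2\eps c_e$. Since $\pi_t\le2p_t$ implies $\Var_{\pi_t}\le2\Var_{p_t}$, its conditional variances sum to at most $V=2\eps c_e^2$. Freedman's inequality~\cite{Fre} bounds the probability of a deviation $x$ by $2\exp(-x^2/(2V+2Rx/3))$. For $x=c_e/2$ this is at most $2\exp(-1/(20\eps))$.

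If $z\ne0$, then we may centre $\varphi_{t+1}$ at its $p_t$-mean, since $z$ has sum zero. Using $p_t\ge1/(2n)$, we get
$|\langle\varphi_{t+1},z\rangle|\le2n\|z\|_\infty\Var_{p_t}(\varphi_{t+1})^{1/2}$.
By Cauchy--Schwarz, the second term of $F(e)$ has absolute value at most $2n\|z\|_\infty\sigma(\varphi)/\sqrt m\le c_e/2$.

There are at most $mn^2$ edges. So with probability at least $1-(nm)^{-\gamma}$ we have $|F(e)|\le c_e$ for every $e$, and no truncation occurs. On this event, conservation of flow at the nodes $(v,1),\dots,(v,t)$ gives
\[
\sum_{s<t}\eta_s(v)=\sum_{s\le t}\dv F_s(v)+F\big((v,t)(v,t+1)\big).
\]
Since $X_t=\sum_{s\le t}(p_s-\dv F_s+\xi_s)$, it follows that
\[
X_t(v)-P_t(v)+(t/m)z(v)=\eta_t(v)+F\big((v,t)(v,t+1)\big).
\]
The right side has absolute value at most $2+b_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the baseline $q^Y_t(v\mid D)=\Pr[y_t=v\mid D_t=D]$, defined arbitrarily when $\mu_t(D)=0$. Then $P_t=\E Y_t$. Hence $|P_t(v)-L_t(v)|\le H_v$ and $\E|Y_t(v)-P_t(v)|\le2H_v$.

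Given $D_t$, the bins $a_t$ and $y_t$ are independent and have the same law. So $\chi=2\cross$ in Lemma~\ref{lem:offline}. Lemmas~\ref{lem:offline} and~\ref{lem:chop}, with prices $2H_v$, give
\[
\vol(A)\le68\move_H(A)\big(\cross(A)+\move_H(A)\big).
\]
Thus~\eqref{eq:cut} holds with $h_v=68H_v$. Apply Lemma~\ref{lem:key} with $1/\eps=20(\gamma+3)\log(nm)$, and then Lemma~\ref{lem:run} with $z=0$. As $b_v=\Oh(H_v\log^3(nm))$, the first statement follows.

For the second statement take $L_t(v)=t/n$, and let every $H_v$ be one more than the infimum. The gap never exceeds $m$, so the failure event adds at most $1$ to the expectation.
\end{proof}

To handle infinitely many balls we work in epochs, each of which removes the imbalance left by its predecessors.

\begin{lemma}\label{lem:epoch}
Suppose that a baseline satisfies $p_t(v)\ge1/(2n)$ and $|P_t(v)-t/n|\le H$ for all $t$ and $v$. Suppose that every block of $\tau$ consecutive balls has an $\eps$-quiet plan with all storage capacities equal to $b$, where $1/\eps=20(\gamma+5)\log(n\tau)$. Put $G=b+2H+2$. If $\tau\ge64n^2G^2$, then an online strategy maintains gap $6G+2$.
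\end{lemma}

\begin{proof}
Let $x_t=X_t-(t/n)\one$. Epoch $j\ge0$ consists of the balls $j\tau+1,\dots,(j+1)\tau$. Put $R_j=\|x_{j\tau}\|_\infty$ and $Q_j=(R_j-2G)^+$. In epoch $j$, run Lemma~\ref{lem:run} with $z=\min\{1,2G/R_j\}\,x_{j\tau}$, or with $z=0$ if $R_j=0$. Conditional on the past, the epoch fails with probability at most $\delta=(n\tau)^{-\gamma-2}$. If it succeeds, then
\[
\|x_{j\tau+s}-x_{j\tau}+(s/\tau)z\|_\infty\le G\qquad(0\le s\le\tau).
\]
In that case $R_{j+1}\le Q_j+G$, and so $Q_{j+1}\le(Q_j-1)^+$. If it fails, then $Q_{j+1}\le Q_j+\tau$.

Let $U_j=\e^{Q_j/\tau}-1$. Success gives $U_{j+1}\le\e^{-1/\tau}U_j$, and failure gives $U_{j+1}\le\e U_j+2$. Since $\delta\le1/(12\tau)$,
\[
\E U_{j+1}\le\Big(1-\frac1{4\tau}\Big)\E U_j+2\delta .
\]
As $U_0=0$, we obtain $\E U_j\le8\tau\delta$, and hence $\E Q_j\le8\tau^2\delta$. For $t$ in epoch $j$ we have $\|x_t\|_\infty\le3G+Q_j+\tau\one[\text{epoch $j$ fails}]$. Therefore
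\[
\E(\|x_t\|_\infty-3G)^+\le9\tau^2\delta\le n^{-\gamma}.
\]
The lemma follows from $\Gap(X_t)\le2\|x_t\|_\infty$ and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forever}]
Suppose first that all the $\mu_t$ are equal. Average the rules $q^Y_t$ over $t\le T$, and take a limit point as $T\to\infty$. The resulting rule gives a bin with law $\lim_T\E Y_T/T$, which is uniform. So in both cases there is a baseline $q^0$ under which every ball goes to a uniform bin.

Use the baseline $q=(q^Y+q^0)/2$. Then $p_t(v)\ge1/(2n)$ and $|P_t(v)-t/n|\le H$, so $\E|Y_t(v)-P_t(v)|\le2H$. Since $q^Y\le2q$, we have $\chi\le4\cross$. Lemmas~\ref{lem:offline} and~\ref{lem:chop} now give~\eqref{eq:cut} with all prices equal to $136H$.

Let $\tau=\lceil C(nH)^3\rceil$. Lemma~\ref{lem:key} supplies the plans required by Lemma~\ref{lem:epoch}, with $G=\Oh(H\log^3(n\tau))$, where the implied constant does not depend on $C$. Thus $\tau\ge64n^2G^2$ when $C$ is a large enough constant, and Lemma~\ref{lem:epoch} completes the proof.
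\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Use the uniform baseline, for which $P_t(v)=t/n$. For the lower bound, suppose that $H=1+\sup_t\E\Gap(Y_t)$ is finite. Both $a_t$ and $y_t$ lie in $D_t$, so $\chi\le\spl$. Lemmas~\ref{lem:offline} and~\ref{lem:chop} give
\[
\vol(A)\le17H\move(A)\big(\spl(A)+H\move(A)\big)\le\big(\spl(A)+17H\move(A)\big)^2 .
\]
Hence $h^*\le17H$.

For the upper bound, suppose that $S$ splits a set $D$ of size $s\le d$. Given $D_t=D$, the probability that $a_t\in S$ and $a'_t\notin S$ is at least $(s-1)/s^2$. Consequently
\begin{equation}\label{eq:split}
\Pr[a_t\in S,\ a'_t\notin S]\ge\frac1{2d}\Pr[S\text{ splits }D_t].
\end{equation}
Apply Lemma~\ref{lem:chop} with $\chi=\spl$ and all prices equal to $h^*$. Together with~\eqref{eq:split}, it gives~\eqref{eq:cut} with all prices equal to $34dh^*$. We finish as in the previous proof, with $\tau=\lceil C(ndh^*)^3\rceil$, noting that we may assume $d\le n$.
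\end{proof}

\section{Existence of a Quiet Plan}\label{sec:plan}

We now work towards Lemma~\ref{lem:key}. For a function $\varphi$ on the nodes of $\N$, define its total variation by
\[
\TV(\varphi)=\sum_{xy}c_{xy}\,|\varphi(x)-\varphi(y)|,
\]
where the sum is over all edges. In the following theorem the layer edges may have any positive capacities. What matters is that the storage capacity of a bin does not change with time.

\begin{theorem}[Causal Routing]\label{thm:causal}
The network $\N$ has a plan with $\TV(\varphi_e)\le\alpha c_e$ for every edge $e$, where $\alpha=52(1+\log(nm))$.
\end{theorem}

In routing terms, if a demand vector can be routed within the capacities, then the corresponding linear combination of the flows $f_x$ routes it with congestion at most $\alpha$.

\begin{proof}
Consider the vectors $u$, indexed by edges, such that some plan has $\TV(\varphi_e)\le u_e$ for all $e$. They form a nonempty polyhedron, which lies in the nonnegative orthant and is closed under increasing coordinates. If $\alpha c$ is not in this polyhedron, then a nonnegative vector $\ell$ separates them strictly. After a small increase we may assume that every $\ell_e$ is positive.

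Write $\|f\|=\sum_e\ell_e|f(e)|$, and note that $\sum_e\ell_e\TV(\varphi_e)=\sum_{xy}c_{xy}\|f_x-f_y\|$. It therefore suffices to find, for any positive lengths $\ell_e$, a plan with
\begin{equation}\label{eq:dual}
\sum_{xy}c_{xy}\|f_x-f_y\|\le\alpha\sum_ec_e\ell_e .
\end{equation}

\emph{Centres.} Each $\N_t$ is connected, and $\N_{m+1}=\{\bot\}$. Let $\dist_t$ be the distance in $\N_t$ with respect to $\ell$, and let $B_t(x,r)$ be the closed ball of radius $r$ about $x$ in $\N_t$. For $x\in\N_{t+1}$ we have $B_{t+1}(x,r)\subseteq B_t(x,r)$.

Order the nodes with $\bot$ first and the others uniformly at random. Let $\cen_t(x,r)$ be the first node of $B_t(x,r)$. Put $K=1+\log(nm)$. For a nonempty set $B$ of nodes, let $\Lambda(B)=K$ if $\bot\in B$, and $\Lambda(B)=\log|B|$ otherwise. Then $\Lambda$ is monotone, and for $B\subseteq B'$,
\begin{equation}\label{eq:first}
\Pr[B\text{ and }B'\text{ have different first nodes}]\le\Lambda(B')-\Lambda(B).
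\end{equation}
Indeed, if $\bot\notin B'$ then the probability is $1-|B|/|B'|\le\log(|B'|/|B|)$. If $\bot\in B'\setminus B$ then the right side is at least $1$, and if $\bot\in B$ then both sides vanish.

\emph{Changing the node.} Let $x,y\in\N_t$ and $\delta=\dist_t(x,y)$. For $r\ge\delta$, both $B_t(x,r)$ and $B_t(y,r)$ contain $B_t(x,r-\delta)$ and are contained in $B_t(x,r+\delta)$. The function $g(r)=\Lambda(B_t(x,r))$ is nondecreasing, with values in $[0,K]$. Hence~\eqref{eq:first} gives
\begin{equation}\label{eq:node}
\int_0^\infty\Pr[\cen_t(x,r)\ne\cen_t(y,r)]\,dr\le\delta+\int_\delta^\infty\big(g(r+\delta)-g(r-\delta)\big)\,dr\le3K\delta .
\end{equation}

\emph{Changing the time.} For $x\in\N_t$, define the potential
\[
\Psi_t(x)=\int_0^\infty\big(K-\Lambda(B_t(x,r))\big)\,dr .
\]
It is finite and nonnegative, and $\Psi_t(\bot)=0$. Since $B_t(y,r)\subseteq B_t(x,r+\dist_t(x,y))$, we have $\Psi_t(x)\le\Psi_t(y)+K\dist_t(x,y)$.

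Fix a bin $v$. Write $x_t=(v,t)$, and let $\ell_t$ be the length of the storage edge $x_tx_{t+1}$. By~\eqref{eq:first},
\begin{align*}
\int_0^\infty\Pr[\cen_t(x_{t+1},r)\ne\cen_{t+1}(x_{t+1},r)]\,dr
&\le\Psi_{t+1}(x_{t+1})-\Psi_t(x_{t+1})\\
&\le\Psi_{t+1}(x_{t+1})-\Psi_t(x_t)+K\ell_t .
\end{align*}
Sum this over $t=1,\dots,m$. The potentials telescope to $\Psi_{m+1}(\bot)-\Psi_1(x_1)\le0$, so the total is at most $K\sum_t\ell_t$.

Now put $\cen(x,r)=\cen_t(x,r)$ when $x$ is in layer $t$, and $\cen(\bot,r)=\bot$. Let
\[
J(x,y)=\int_0^\infty\Pr[\cen(x,r)\ne\cen(y,r)]\,dr .
\]
For a layer edge, \eqref{eq:node} gives $J(x,y)\le3K\ell_{xy}$. For the storage edges of $v$, \eqref{eq:node} and the telescoping bound give $\sum_tJ(x_t,x_{t+1})\le4K\sum_t\ell_t$. These storage edges all have the same capacity, so
\begin{equation}\label{eq:J}
\sum_{xy}c_{xy}J(x,y)\le4K\sum_ec_e\ell_e .
\end{equation}

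\emph{The flows.} Choose $\theta$ uniformly from $[0,1)$, independently of the ordering, and put $r_j=2^{j+\theta}$ for $j\in\mathbb Z$. For nodes $u,u'$ with $\dist_1(u,u')\le3r_j$, let $s$ be the \emph{largest} index such that $u,u'\in\N_s$ and $\dist_s(u,u')\le3r_j$. Let $\Gamma_j(u,u')$ be the unit flow along a shortest path from $u$ to $u'$ in $\N_s$, with ties broken by a fixed rule. This flow is zero if $u=u'$. Define
\[
f_x=\sum_{j\in\mathbb Z}\Gamma_j\big(\cen(x,r_j),\cen(x,r_{j+1})\big).
\]
Let $x$ lie in layer $t$. The two centres in the $j$-th term belong to $\N_t$, and their distance there is at most $r_j+r_{j+1}=3r_j$. So the term is defined, and it is supported on $\N_t$ because $s\ge t$. We have $\cen(x,r)=x$ for small $r$ and $\cen(x,r)=\bot$ for large $r$. Hence the sum is finite and is a unit flow from $x$ to $\bot$. Thus $(f_x)$ is a plan.

The flow $\Gamma_j(u,u')$ has norm at most $3r_j$, and it does not depend on the node that uses it. A disagreement between the centres of $x$ and $y$ at radius $r_j$ affects only the terms $j$ and $j-1$. Therefore
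\[
\|f_x-f_y\|\le\sum_j(6r_j+6r_{j-1})\,\one[\cen(x,r_j)\ne\cen(y,r_j)].
\]
For nonnegative $g$ we have $\E\sum_jr_jg(r_j)=(\log2)^{-1}\int_0^\infty g(r)\,dr$. It follows that
\[
\E\|f_x-f_y\|\le\frac{9}{\log2}J(x,y)\le13J(x,y).
\]
By~\eqref{eq:J}, inequality~\eqref{eq:dual} holds in expectation, and so it holds for some outcome.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Put $\lambda=4\alpha^2/\eps$, so that $b_v=2\lambda h_v$. A set of nodes that avoids $\bot$ is the same thing as a moving cut $A$ that is empty outside the block. Let $M=\move_h(A)$.

The layer edges leaving $A$ have total capacity $\cross(A)$. The storage edges leaving $A$ account for every term of $M$ except the initial step from $\emptyset$ to $A_1$. Each bin of $A_1$ leaves the cut later, so that step accounts for at most $M/2$. Thus
\[
\TV(\one_A)\ge\cross(A)+\lambda M .
\]
We have $A_t\ne A_{t+1}$ for at most $M$ values of $t$, and $M\le M^2$. Minkowski's inequality and~\eqref{eq:cut} now give
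\[
\sigma(\one_A)\le\sqrt{\vol(A)}+\sqrt M\le2\sqrt{M(\cross(A)+M)}\le\frac2{\sqrt\lambda}\TV(\one_A).
\]

Any $\varphi$ with $\varphi(\bot)=0$ can be written as
\[
\varphi=\int_0^\infty\big(\one_{\{\varphi>r\}}-\one_{\{\varphi<-r\}}\big)\,dr,
\qquad\text{with}\qquad
\TV(\varphi)=\int_0^\infty\big(\TV(\one_{\{\varphi>r\}})+\TV(\one_{\{\varphi<-r\}})\big)\,dr .
\]
Since $\sigma$ is a seminorm, it follows that $\sigma(\varphi)\le2\TV(\varphi)/\sqrt\lambda$. Summing along the storage edges from $(v,t)$ to $\bot$ also gives $|\varphi(v,t)|\le\TV(\varphi)/b_v$.

For the plan of Theorem~\ref{thm:causal}, we conclude that $\sigma(\varphi_e)^2\le4\alpha^2c_e^2/\lambda=\eps c_e^2$ and $\max_x|\varphi_e(x)|\le\alpha c_e/(2\lambda)\le\eps c_e$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

The proof follows a slowly decaying Fourier mode, in the manner of Wilson~\cite{Wil}. A diffusive obstruction also underlies the bound of~\cite{Oke1} for local rules on a fixed cycle. The obstruction here applies to every strategy with no lookahead.

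\begin{proof}
Let $k=n/2$. Divide the balls into rounds $j=0,1,\dots$ of $n$ balls each. In round $j$, the bins occupy the positions $j/2,\ j/2+1,\dots,j/2+k-1$ on a circle of length $k$, with two bins at each position. Each ball picks a position uniformly and independently, and is offered the two bins there. At the end of the round, an independent fair coin at each position sends one bin forwards by $1/2$ and the other backwards by $1/2$.

The pair at position $s+1/2$ in round $j+1$ has one bin from each of the pairs at positions $s$ and $s+1$ in round $j$. So the union of two consecutive matchings is connected. Each edge of a matching is offered twice in expectation during its round. Hence $h^*\le2$ by Proposition~\ref{pro:window}.

Let $\psi_j(v)=\exp(2\pi\mathrm{i}s/k)$, where $s$ is the position of $v$ in round $j$, and put
\[
Z_j=\sum_v\psi_j(v)X_{jn}(v).
\]
As $\sum_v\psi_j(v)=0$, we have $|Z_j|\le n\Gap(X_{jn})$. Let $\zeta_j$ be the sum of $\exp(2\pi\mathrm is/k)$ over the positions $s$ picked by the balls of round $j$. Whatever the strategy does,
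\[
\sum_v\psi_j(v)X_{(j+1)n}(v)=Z_j+\zeta_j .
\]

Condition on the positions picked by all the balls, on the private randomness of the strategy, and on the coins of the rounds before $j$. This determines $X_{(j+1)n}$, since the strategy has no lookahead, while the coins of round $j$ remain fair. So $Z_{j+1}$ has conditional mean $\rho(Z_j+\zeta_j)$, where $\rho=\cos(\pi/k)$. By induction, the mean of $Z_T$ given only the positions picked by the balls is
\[
S=\sum_{j<T}\rho^{T-j}\zeta_j .
\]
This is a sum of independent terms, one for each ball, of mean zero and modulus at most $1$. For $T\ge k^2$ we have $\E|S|^2=n\sum_{i=1}^T\rho^{2i}=\Omega(n^3)$, because $\rho^2\ge1-\pi^2/k^2$. Applying~\eqref{eq:moment} to the real or imaginary part gives $\E|S|=\Omega(n^{3/2})$. By Jensen's inequality,
\[
\E\Gap(X_{Tn})\ge\E|Z_T|/n\ge\E|S|/n=\Omega(\sqrt n).\qedhere
\]
\end{proof}

\section{Balanced Allocation on Connected Hypergraphs}\label{sec:connected}

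To prove Theorem~\ref{thm:connected} we construct a quiet plan explicitly, so that its flows in layer $t$ depend only on $\mu_1,\dots,\mu_t$. The plan spreads each error over groups of bins whose sizes double from one phase to the next.

Use the uniform baseline and put $\omega=\kappa/(2d)$. By~\eqref{eq:split}, every cut in every layer has capacity at least $\omega/n$. The cut around a single bin has capacity at most $1/n$, so $\omega\le1$. Put $\beta=2n/\omega$.

\begin{lemma}\label{lem:average}
For every $t$ and every integer $1\le k\le n$, there are a doubly stochastic matrix $Q_{t,k}$ and vectors $g_{e,k}\in\R^n$, indexed by the edges $e$ of layer $t$, with the following properties. They depend only on $\mu_t$, $\omega$ and $k$. The entries of $Q_{t,k}$ are at most $1/k$, and
\[
\|g_{e,k}\|_\infty\le\beta c_e,\qquad\|g_{e,k}\|_2\le\beta c_e\sqrt k .
\]
For every $z\in\R^n$, the flow $e\mapsto\langle g_{e,k},z\rangle$ has net outflow $z-Q_{t,k}z$.
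\end{lemma}

\begin{proof}
We use the fractional form of the Nash-Williams--Tutte theorem~\cite{NW,Tut}: if every cut has weight at least $2$, then some random spanning tree contains each edge with probability at most its weight. Apply this to layer $t$ with weights $\beta c_e$.

Root the tree and list the bins in depth-first preorder. Divide the list into consecutive groups, each of size at least $k$ and less than $2k$. Let $Q$ be the orthogonal projection that averages within each group. There is a unique flow on the tree with net outflow $z-Qz$. It sends $\langle(I-Q)\one_S,z\rangle$ along the edge that leaves a subtree $S$.

The set $S$ is an interval of the list, so $(I-Q)\one_S$ vanishes outside at most two groups. Its entries lie in $[-1,1]$, and a group of size $s$ contributes at most $s/4$ to its squared norm. Hence that squared norm is at most $k$. Taking expectations over the tree proves the lemma.
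\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
Fix a block of balls and $0<\eps\le1$. Put
\[
J=\lceil\log_2n\rceil,\qquad T=\Big\lceil\frac{4nJ}{\omega^2\eps}\Big\rceil,\qquad k_j=\min\{2^j,n\},\qquad\tau_j=2^jT .
\]
We describe $f_{(v,s)}$. Starting with layer $s$, divide the layers into phases $j=1,\dots,J$ of lengths $\tau_j$. Let $z^0=\one_{\{v\}}$. In each layer $t$ of phase $j$, use the flow of Lemma~\ref{lem:average} for $k=k_j$ and the vector $z^{j-1}/\tau_j$. The storage edges carry the resulting vector to the next layer. At the end of phase $j$, they carry the average of $Q_{t,k_j}z^{j-1}$ over the layers $t$ of the phase, and we call this vector $z^j$. After phase $J$ the storage edges carry $z^J=\one/n$, and no more layer edges are used. If the block ends earlier, the stored vector simply enters $\bot$.

By induction, $z^j=M_{s,j}\one_{\{v\}}$ for a doubly stochastic matrix $M_{s,j}$ with entries at most $1/k_j$. We now check that the plan is quiet. Since $p_t$ is uniform, $\Var_{p_t}(g)\le\|g\|_2^2/n$. Also, a given layer belongs to phase $j$ for at most $\tau_j$ starting layers $s$.

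Let $e$ be a layer edge. For such a starting layer, $\varphi_e(\cdot,s)=M_{s,j-1}^{\mathsf T}g_{e,k_j}/\tau_j$. Doubly stochastic matrices increase neither the maximum norm nor the Euclidean norm. Hence $\max_x|\varphi_e(x)|\le\beta c_e/T\le\eps c_e$, and
\[
\sigma(\varphi_e)^2\le\sum_{j=1}^J\tau_j\cdot\frac{\beta^2c_e^2k_j}{n\tau_j^2}\le\frac{4nJ}{\omega^2T}\,c_e^2\le\eps c_e^2 .
\]

Let $e$ be a storage edge leaving a layer of phase $j$. Then $\varphi_e(\cdot,s)$ is a row of a convex combination of $M_{s,j-1}$ and matrices $Q_{t,k_j}M_{s,j-1}$. It is therefore a probability vector with entries at most $2^{1-j}$, and its squared norm is at most $2^{1-j}$. After phase $J$ the row is constant and has variance zero. Hence $\max_x|\varphi_e(x)|\le1$, and
\[
\sigma(\varphi_e)^2\le\sum_{j=1}^J\frac{\tau_j2^{1-j}}{n}=\frac{2JT}n\le\frac{16J^2}{\omega^2\eps}.
\]
So the plan is $\eps$-quiet for the storage capacity $b=4J/(\omega\eps)$.

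Apply Lemma~\ref{lem:epoch} with $H=0$ and $\tau=\lceil C(n/\omega)^3\rceil$, where $C$ is a large constant. The resulting strategy maintains gap $\Oh(\omega^{-1}\log n\log(n/\omega))$. To place ball $t$, it needs only $w_t$ and the flows of the plan in that ball's layer. These are determined by $\mu_1,\dots,\mu_t$, so the strategy has no lookahead.
\end{proof}

\section{Proofs of Proposition~\ref{pro:window} and Corollary~\ref{cor:queue}}\label{sec:deferred}

\begin{proof}[Proof of Proposition~\ref{pro:window}]
Let $A$ be a moving cut, and consider a window that contributes to $\vol(A)$. If $A_t$ changes within the window, then the window contributes at least $1$ to $\move(A)$. Otherwise $A_t$ is a fixed nonempty proper set there, and the window contributes at least $1$ to $\spl(A)$. So there are at most $\spl(A)+\move(A)$ such windows.

Since $|A_t|\le\move(A)$ for every $t$, each window contributes at most $W\move(A)$ to the volume. Therefore
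\[
\vol(A)\le W\move(A)\big(\spl(A)+\move(A)\big)\le\big(\spl(A)+W\move(A)\big)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:queue}]
Treat the servers as bins, and add an extra bin $0$. Each job is a ball. Each slot of server $v$ is also a ball, with choice set $\{v,0\}$. Let $L_t(v)$ be the number of slots of $v$ among the first $t$ events, and let $L_t(0)=0$.

Extend the offline assignment by placing a slot ball in $v$ if the queue of $v$ is empty, and in $0$ otherwise. Then $Y_t(v)-L_t(v)$ is the length of that queue. So Theorem~\ref{thm:main} applies with $H_v=Q+1$ for every server and $H_0=m$. With the required probability, the resulting strategy keeps $|X_t(v)-L_t(v)|\le G$ for every server $v$ and all $t$, where $G=\Oh((Q+1)\log^3(nm))$.

Send the jobs where this strategy places them. In any interval of events, the number of jobs sent to $v$ exceeds its number of slots by at most $2G$. The length of a queue is the largest such excess over the intervals ending at the current time, so it is at most $2G$.
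\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABFGK} S.~Anand, K.~Bringmann, T.~Friedrich, N.~Garg and A.~Kumar. Minimizing maximum (weighted) flow-time on related and unrelated machines. \emph{Algorithmica} 77, 2017.
\bibitem{ABKU} Y.~Azar, A.~Broder, A.~Karlin and E.~Upfal. Balanced allocations. \emph{SIAM J. Comput.} 29, 1999.
\bibitem{BF} N.~Bansal and O.~Feldheim. The power of two choices in graphical allocation. \emph{STOC}, 2022.
\bibitem{BPSS} N.~Bansal, M.~Prabhu, S.~Singla and S.~M.~Sundaram. Online graph balancing and the power of two choices. arXiv:2604.04159, 2026.
\bibitem{BCSV} P.~Berenbrink, A.~Czumaj, A.~Steger and B.~V\"ocking. Balanced allocations: the heavily loaded case. \emph{SIAM J. Comput.} 35, 2006.
\bibitem{CKR} G.~Calinescu, H.~Karloff and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.} 34, 2005.
\bibitem{FRT} J.~Fakcharoenphol, S.~Rao and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.} 69, 2004.
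\bibitem{FG} S.~Forster and G.~Goranci. Dynamic low-stretch trees via dynamic low-diameter decompositions. \emph{STOC}, 2019.
\bibitem{FGH} S.~Forster, G.~Goranci and M.~Henzinger. Dynamic maintenance of low-stretch probabilistic tree embeddings with applications. \emph{SODA}, 2021.
\bibitem{Fre} D.~Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.
\bibitem{God} P.~B.~Godfrey. Balls and bins with structure: balanced allocations on hypergraphs. \emph{SODA}, 2008.
\bibitem{GMP} C.~Greenhill, B.~Mans and A.~Pourmiri. Balanced allocation on hypergraphs. arXiv:2006.07588. Preliminary version in \emph{APPROX/RANDOM}, 2020.
\bibitem{KP} K.~Kenthapadi and R.~Panigrahy. Balanced allocation on graphs. \emph{SODA}, 2006.
\bibitem{MOS} V.~Manshadi, S.~Oveis Gharan and A.~Saberi. Online stochastic matching: online actions based on offline statistics. \emph{Math. Oper. Res.} 37, 2012.
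\bibitem{NW} C.~St.~J.~A.~Nash-Williams. Edge-disjoint spanning trees of finite graphs. \emph{J. London Math. Soc.} 36, 1961.
\bibitem{Oke1} O.~Okechukwu. Local decisions, diffusive influence, and lower bounds for graphical balanced allocation. arXiv:2609.38726, 2026.
\bibitem{Oke2} O.~Okechukwu. Sharper bounds for graphical two-choice allocation. arXiv:2611.01369, 2026.
\bibitem{PTW} Y.~Peres, K.~Talwar and U.~Wieder. Graphical balanced allocations and the $(1+\beta)$-choice process. \emph{Random Struct. Algorithms} 47, 2015.
\bibitem{Racke} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. \emph{STOC}, 2008.
\bibitem{Tut} W.~T.~Tutte. On the problem of decomposing a graph into $n$ connected factors. \emph{J. London Math. Soc.} 36, 1961.
\bibitem{Wil} D.~B.~Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004.
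\end{thebibliography}

\end{document}
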